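\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}\newcommand\F{\mathbb F}\newcommand\T{\mathbb T}\newcommand\E{\mathbb E}
\newcommand\SL{\mathrm{SL}}\newcommand\GL{\mathrm{GL}}\newcommand\Sp{\mathrm{Sp}}\newcommand\St{\mathrm{St}}
\newcommand\Gal{\mathrm{Gal}}\newcommand\Ind{\mathrm{Ind}}\newcommand\Frob{\mathrm{Frob}}\newcommand\tors{\mathrm{tors}}
\newcommand\m{\mathfrak m}\newcommand\g{\mathfrak g}\newcommand\ap{\mathbf a}
\newcommand\A{\mathcal A}\newcommand\W{\mathcal W}\newcommand\LL{\mathcal L}\newcommand\OO{\mathcal O}
\DeclareMathOperator\tr{tr}
\newtheorem{introth}{Theorem}\renewcommand\theintroth{\Alph{introth}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

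\title{Homology torsion growth of $\SL_d(\Z)$ beyond the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the torsion homology of the principal congruence subgroups $\Gamma(N)\le\SL_d(\Z)$ grows subexponentially in every degree $j\le d-2+\lfloor (d+1)/5\rfloor$, as $N$ runs through a set of density one. The range known before was $j\le d-2$. For $\SL_4(\Z)$ this gives, along these levels, all the vanishing conjectured by Bergeron and Venkatesh.

The main step shows that most periods from $\GL_4$ to $\GL_3$ of torsion modular symbols vanish. It plays a norm relation against a Taylor--Wiles dimension count.
\end{abstract}

\maketitle

\section{Introduction}

The torsion in the homology of a finite index subgroup of an arithmetic group is at most exponential in the index. Bergeron and Venkatesh \cite{BV} predict when an exponential rate is attained. For congruence subgroups $\Gamma_n$ of $\Gamma=\SL_d(\Z)$, $d\ge3$, their conjecture says that
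\begin{equation}\label{main}
\frac{\log|H_j(\Gamma_n,\Z)_\tors|}{[\Gamma:\Gamma_n]}\longrightarrow0
\end{equation}
unless $(d,j)$ is $(3,2)$ or $(4,4)$.

Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved \eqref{main} for $j\le d-2$ and all sequences of distinct finite index subgroups. In degree one this goes back to \cite{AGN}, and Slutsky \cite{Slu} has recently treated that degree for general higher rank lattices. These results stop below the rank $d-1$, the degree in which the top homology of the Tits building starts to contribute. As far as we know, \eqref{main} was not known in degree $d-1$ for any $d\ge4$ and any sequence. Since it should fail there for $d=3$, a proof has to distinguish $\SL_4$ from $\SL_3$.

\subsection{Main results}

Let $\Gamma(N)$ be the principal congruence subgroup of level $N\ge3$, and put
$$f(d)=\lfloor (d+1)/5\rfloor .$$
Let $w_m(N,y)$ be the minimum, over the invertible classes modulo $m$, of the number of primes $\ell\le y$ in the class that divide $N$ exactly once. Write $w_m(N)=w_m(N,\infty)$. A sequence $(N_n)$ is \textbf{rich} if $\lim_{y\to\infty}\liminf_n w_m(N_n,y)=\infty$ for every $m$. The products of the first $n$ primes are an example, and they define a residual chain.

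\begin{introth}\label{A}
Let $d\ge4$, and suppose that $j\le d-2+f(d)$ or $j\ge\binom d2-f(d)$. Then
$$\frac{\log|H_j(\Gamma(N),\Z)_\tors|}{[\Gamma:\Gamma(N)]}\longrightarrow0$$
along every rich sequence, and also as $N\to\infty$ in a set of natural density one.
\end{introth}

For $d=4$ the only degree left out is the conjectured exception.

\begin{introth}\label{B}
For $\SL_4(\Z)$, the limit \eqref{main} holds for every $j\ne4$ along the principal congruence subgroups whose levels lie in a set of density one.
\end{introth}

For Betti numbers we obtain a bound at every level.

\begin{introth}\label{C}
Let $d\ge4$. There are $m$, $C$ and $\theta<1$, depending only on $d$, such that for every $N$, every field $K$ and every $j\le d-2+f(d)$,
$$\dim_KH_j(\Gamma(N),K)\le C\,\theta^{w_m(N)}\,[\Gamma:\Gamma(N)].$$
\end{introth}

\subsection{Structure and arguments}

Write $G_d=\GL_d(\Z)$. Let $\St_d$ be the Steinberg module of $\Q^d$ and $\ap\in\St_d$ the standard apartment. Up to boundary terms, homology in degree $j$ is homology with coefficients in $\St_d$ in degree $j-d+1$. Our central result is an exact vanishing statement. For $r\in\{61,73\}$, Section~\ref{S2} defines by congruences four \emph{types} of primes $\ell$, and for each such prime an idempotent $e_\ell\in\Q[\GL_4(\F_\ell)]$.

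\begin{introth}\label{D}
Let $\ell_1,\dots,\ell_4$ be primes of types $1,\dots,4$, each dividing $N$ exactly once, and let $e=\prod e_{\ell_i}$. For every prime $p\notin\{r,\ell_1,\dots,\ell_4\}$,
$$\ap\otimes e=0\quad\text{in}\quad H_0\big(G_4,\St_4\otimes\Z_{(p)}[\GL_4(\Z/N)]\big).$$
\end{introth}

Here is the idea. A modular symbol on $\GL_4$ restricts to a class in $H^2$ of $\GL_3$. By a relation of Mazur--Tate type \cite{MT}, this class is a norm from arbitrarily deep Taylor--Wiles levels. But the deformation rings of $\GL_3/\Q$ are one dimension too small for such norms to exist. This is the positive defect exploited by Calegari and Geraghty \cite{CG}; see also \cite{KT,Ven}.

The dimension count needs a condition at $p$ on Galois representations attached to torsion classes. Over CM fields such conditions are obtained in \cite{ACC,AHTW}. We need only a crude one, but over $\Q$, for every $p$ and every level at $p$. Sections~\ref{S3} and~\ref{S4} prove it by making the congruences of Boxer \cite{Box} and Goldring--Koskivirta \cite{GK} uniform in the tame level. The passage from Betti classes to coherent boundary classes is announced in \cite[\S1.3]{Box}. Theorem~\ref{D} is proved in Section~\ref{S5}. Section~\ref{S6} propagates it to higher degrees, and Section~\ref{S7} bounds the torsion.

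Like Scholze's theorem \cite{Sch} over $\Q$, our proofs use Arthur's classification for symplectic groups \cite{Art}. Its last ingredients are supplied by the preprints \cite{AGI,HD}.

\subsection{Limitations and questions}

Theorem~\ref{A} falls short of the full conjecture in two ways. For $d\ge5$ the middle degrees remain open. Also, unlike \cite{ABFG}, it does not cover all sequences: we use the many prime factors of $N$ to make most of the relevant Galois representations irreducible.

\begin{question}
Does \eqref{main} hold for $(d,j)=(4,3)$ along prime power levels?
\end{question}

\section{Steinberg modules and idempotents}\label{S2}

\subsection{Steinberg modules}

The Tits building of $\Q^d$ is a wedge of $(d-2)$-spheres, with top reduced homology $\St_d$. We use the following facts.
\begin{itemize}
\item[(S1)] $\St_d$ has a resolution by finitely generated free $\Z G_d$-modules, and $H_i(\Gamma(N),\St_d)\cong H^{\binom d2-i}(\Gamma(N),\Z)$ \cite{BS}.
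\item[(S2)] $\ap$ generates $\St_d$ over $\Z G_d$ \cite{AR}.
\item[(S3)] For every flag, concatenation of apartments gives an isomorphism $\bigoplus\bigotimes_i\St(V_i)\cong\St_d$, the sum being over the splittings $\Q^d=\bigoplus V_i$ of the flag \cite{Ree}.
\item[(S4)] For $d\ge3$, the rational Betti numbers of $\Gamma(N)$ are $o([\Gamma:\Gamma(N)])$, because the $\ell^2$-Betti numbers of $\Gamma$ vanish \cite{Luc}.
\end{itemize}

\begin{lemma}\label{bdry}
Let $\ell\nmid N'$ be prime. Let $L$ be a module for $\GL_d(\F_\ell)\times\GL_d(\Z/N')$ over $\Z[1/\ell]$, with no nonzero vector fixed by the unipotent radical of a proper parabolic subgroup of $\GL_d(\F_\ell)$. Then the $G_d$-equivariant homology and cohomology of the building with coefficients in $L$ vanish. In particular $H_j(G_d,L)=H_{j-d+1}(G_d,\St_d\otimes L)$.
\end{lemma}

\begin{proof}
The stabilizer of a simplex has a normal abelian subgroup $U(\Z)$, where $U$ is the unipotent radical of a maximal parabolic subgroup. Lift the elements of $U(\F_\ell)$ to elements congruent to $1$ modulo $N'$. Their average has augmentation $1$ and kills $L$. So $L$ has no homology or cohomology over $U(\Z)$, hence none over the stabilizer.
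\end{proof}

\subsection{Idempotents}

Let $r\ne\ell$ be primes. An irreducible character of $\GL_g(\F_\ell)$ lies in the Lusztig series of a semisimple class. Call the $r$-part of this class its \textbf{label}. Let $e_g^0$, $e_g^1$, $e_g^+$ be the central idempotents of $\Q[\GL_g(\F_\ell)]$ selecting the characters whose label has, respectively, no, exactly one, and at least one eigenvalue different from $1$. They are $p$-integral for $p\ne r,\ell$, since the $p'$-part of the semisimple class is constant on $p$-blocks \cite{BM}. If $\ell$ has order $g$ modulo $r$, then $e_g^+$ selects only cuspidal characters.

Let $r\in\{61,73\}$. A prime $\ell\equiv1\pmod 3$ has \textbf{type} $i\le4$ if it has order $i$ modulo $r$. Embed $\GL_3$ in $\GL_4$ as the upper left block, and set
$$e_\ell=e_4^0e_3^1\ \ (\text{type }1),\qquad e_\ell=e_3^+\ \ (\text{types }2,3),\qquad e_\ell=e_4^+\ \ (\text{type }4).$$
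The \textbf{mass} of an idempotent is its rank in the regular representation divided by the order of the group.

\begin{lemma}\label{mass}
For large $\ell\not\equiv1\pmod{r^2}$, the mass of $e_\ell$ is bounded below by a positive constant. For fixed $g$ and any fixed $r$, so is that of $e_g^+$ when $\ell$ is large and has order at most $g$ modulo $r$.
\end{lemma}

\begin{proof}
A regular semisimple class gives one character, of degree $(1+o(1))\ell^{\binom g2}$. A maximal torus of order divisible by $r$ meets $\gg\ell^g$ regular classes with nontrivial $r$-part. This settles $e_g^+$. In type $1$, the same count gives positive mass to the cuspidal characters of $\GL_4(\F_\ell)$ with trivial label. Each restricts to the Gelfand--Graev character of $\GL_3(\F_\ell)$, which has degree about $\ell^6$ and contains the character of every regular class. Among these, $e_3^1$ selects $\gg\ell^3$, each of degree about $\ell^3$.
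\end{proof}

Theorem~\ref{D} will be used only through the following consequence.

\begin{corollary}\label{pairs}
Let $d\ge4$. There are $m,C$ and $\theta<1$ such that, for every squarefree $M$, there are two pairs $(E,E')$ of self-adjoint idempotents in $\Q[\GL_d(\Z/M)]$ of mass at least $1-C\theta^{w_m(M)}$, with $E$ commuting with $\GL_3(\Z/M)$ and $E'$ central. Every prime $p$ is \textbf{good} for at least one pair, in the following sense: $E$ and $E'$ are $p$-integral, and for $(M,N')=1$ and every $\Z_{(p)}[\GL_d(\Z/MN')]$-module $L$,
$$\ap\otimes EL=0\ \text{ in }H_0(G_d,\St_d\otimes L),\qquad H_j(G_d,E'L)=H_{j-d+1}(G_d,\St_d\otimes E'L).$$
\end{corollary}

\begin{proof}
Let $r_1=61$ and $r_2=73$, and choose two further primes $r_1',r_2'\equiv1\pmod d$. Put $m=3(r_1r_2r_1'r_2')^2$. Divide the prime factors of $M$ in each invertible class modulo $m$ into two halves. Using the $u$-th halves, define
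$$E=\prod_{i=1}^4\Big(1-\prod_{\ell\text{ of type }i}(1-e_\ell)\Big),\qquad E'=1-\prod_{\ell\text{ of order }d}(1-e_{d,\ell}^+),$$
the first with $r=r_u$ and the second with $r=r_u'$. No prime is involved in both pairs. Now apply Lemma~\ref{mass}, Lemma~\ref{bdry}, and Theorem~\ref{D} together with the map $\St_4\to\St_d$.
\end{proof}

\section{Congruences with Siegel forms of bounded weight}\label{S3}

Fix $g\ge2$ and a prime $p$. Let $S$ be a finite nonempty set of primes different from $p$. All constants in this section are independent of $S$.

\subsection{Setting}

For a level $n\ge3$ with prime factors in $S$, let $\A$ be a smooth projective toroidal compactification of the Siegel variety of genus $g$ over $\overline\F_p$ \cite{FC}. Refining the cone decomposition, we assume that the boundary $D$ has simple normal crossings and that each cone meets the boundary of the positive cone in a single face. Let $\E$ be the Hodge bundle and $\omega=\det\E$. An algebraic representation $W$ of $\GL_g$ defines a bundle $\W$. We use three facts.
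\begin{itemize}
\item[(Z1)] For some effective $D'$ supported on $D$, the class $\omega-\epsilon D'$ is ample for all small $\epsilon>0$ \cite[V.5]{FC}.
\item[(Z2)] Logarithmic de Rham cohomology is a symplectic $F$-zip $\mathcal H$ on $\A$. In particular there are exact sequences $0\to\E\to\mathcal H\to\E^\vee\to0$ and $0\to\E^{\vee(p)}\to\mathcal H\to\E^{(p)}\to0$. The classifying map $\zeta\colon\A\to\mathcal Z$ to the smooth stack of such zips is Hecke invariant and flat.
\item[(Z3)] $\mathcal Z$ has finitely many strata. On the closure of each, a positive power of $\omega$ has a section whose nonvanishing locus is that stratum \cite[\S I.1]{GK}.
\end{itemize}
All three hold for $p=2$ as well. For (Z2) see \cite[\S5]{EvdG} and \cite{Box}. Flatness follows because the fibres, the Ekedahl--Oort strata, have the expected codimension: at a boundary point the zip is the sum of an ordinary zip and that of the abelian part. See \cite{And} for smoothness.

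Let $\widetilde\T$ be the spherical Hecke algebra of $\Sp_{2g}$ outside $S\cup\{p\}$. A \textbf{Hecke module} is a smooth $\Sp_{2g}(\Q_S)$-module with a commuting action of $\widetilde\T$. For a coherent sheaf $\mathcal G$ on $\mathcal Z$, the limits over $n$ of the cohomology of $\zeta^*\mathcal G$ and $\zeta^*\mathcal G(-D)$ are Hecke modules, written $H^i(\mathcal G)$ and $H^i(\mathcal G(-D))$. The usual construction for vector bundles applies, by the projection formula, since $\zeta^*\mathcal G$ is perfect.

For $\lambda=(\lambda_1\ge\dots\ge\lambda_g)$ with $\lambda_g>g$, let $\mathcal S_\lambda$ be the Hecke module of holomorphic cusp forms of weight $\lambda$ over the Witt ring of $\overline\F_p$. A family of Hecke modules indexed by $S$ is \textbf{controlled} if its members have filtrations of bounded length whose graded pieces are subquotients of the $\mathcal S_\lambda$ or of their smooth duals, with $\lambda$ in a fixed finite set $\Theta$.

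For a smooth $\GL_g(\Z_p)$-module $V$, put
$$\mathbf H^i(V)=H^i\big(G_g,C^\infty(\GL_g(\Z_S),V)\big).$$
This is the limit over $n$ of the cohomology of the locally symmetric spaces of $\GL_g$ of level $n$. Let $\mathbf H^i_!(V)$ be the kernel of restriction to the equivariant cohomology of the building. Its unnormalized induction $\Ind\,\mathbf H^i_!(V)$ from the Siegel parabolic is a Hecke module, with $\widetilde\T$ acting through the Satake transform.

Let $\nabla_e$ be the irreducible representation of $\GL_g$ over $\overline\F_p$ with highest weight $(p^e-1)(g-1,\dots,1,0)$. This Steinberg representation is induced from a Borel subgroup and is self-dual up to a power of $\det^{p-1}$. For even $e$ it has a nonzero $\GL_g(\F_p)$-fixed vector, since it restricts to $\nabla_1^{\otimes e}$.

\begin{proposition}\label{control}
Let $V$ be an algebraic representation of $\GL_g$ over $\overline\F_p$. For every sufficiently large $e$ and every $i$, the family $\Ind\,\mathbf H^i_!(V\otimes\nabla_e)$ is controlled.
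\end{proposition}

\subsection{Vanishing uniform in the level}

The next lemma uses a descending induction on Frobenius, as in Fujita's vanishing theorem \cite{Fuj}.

\begin{lemma}\label{kodaira}
Let $Y$ be smooth and projective of dimension $u$ over $\overline\F_p$, with a simple normal crossing divisor $D$. Suppose that $\Omega^1_Y(\log D)$ is filtered by line bundles $\mathcal M_1,\dots,\mathcal M_u$. Let $A$ be a line bundle minus a $\Q$-divisor supported on $D$, and let $1\le i\le u$. If $A-\sum x_b\mathcal M_b$ is ample for all $x\in[0,u-i]^u$, then $H^j(Y,K_Y+\lceil A\rceil)=0$ for $j\ge i$.
\end{lemma}

\begin{proof}
Use descending induction on $i$. The hypothesis passes from $A$ to $pA$. The bundle $\Omega^b(\log D)(-D)$ is filtered by line bundles $K_Y-\sum_{c\in J}\mathcal M_c$. So, by induction, its twists by $\lceil A\rceil$ and by $\lceil pA\rceil$ have no cohomology in degrees $>i$.

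By the Cartier isomorphism and \cite[Lemma 3.3]{Har}, the complex $F_*\Omega^\bullet(\log D)(-D+\lceil pA\rceil)$ has cohomology sheaves $\Omega^b(\log D)(-D+\lceil A\rceil)$. Its two spectral sequences, in total degree $u+i$, exhibit $H^i(K_Y+\lceil A\rceil)$ as a quotient of $H^i(K_Y+\lceil pA\rceil)$. Iterate and apply Serre vanishing.
\end{proof}

Let $Y\to\A$ be the flag bundle of $\E$, and $\LL_\lambda$ the line bundle of weight $\lambda$.

\begin{lemma}\label{vanish}
There is a constant $c_0$ such that $H^{>0}(Y,\LL_\lambda(-D))=0$ at every level, provided that $\lambda_i-\lambda_{i+1}\ge c_0$ for all $i$ and $\lambda_g\ge c_0(\lambda_1-\lambda_g)$.
\end{lemma}

\begin{proof}
Let $\mu_1,\dots,\mu_g$ be the Harder--Narasimhan slopes of $\E$ on a smooth projective curve mapping to $\A$. Comparing polygons in the two sequences of (Z2) gives, for every $j\le g$,
$$p\cdot(\text{sum of the $j$ largest }{-\mu_i})\le(\text{sum of the $j$ largest }|\mu_i|).$$
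These inequalities define a closed cone in $\mathbb R^g$, and we claim that $\sum\mu_i>0$ at its nonzero points. Otherwise let $j\ge1$ be the number of negative $\mu_i$ and $-\sigma$ their sum. The positive $\mu_i$ have sum at most $\sigma$, so the right side is less than $2\sigma$, while the left side is $p\sigma$. This proves the claim. By compactness, $|\mu_i|\le c\deg\omega$ for a constant $c$.

Thus the determinant of the tautological rank $i$ quotient of $\E$, twisted by $ic\,\omega$, is nef on $Y$. For $\lambda$ in the open cone $\lambda_1>\dots>\lambda_g>gc(\lambda_1-\lambda_g)$, the class $\LL_\lambda$ is therefore a nef and relatively ample class plus a positive multiple of $\omega$. By (Z1), $\LL_\lambda-\epsilon D'$ is ample for small $\epsilon$. By Kodaira--Spencer, $\Omega_Y^1(\log D)$ is filtered by the $\LL_\alpha$ for a fixed set of roots $\alpha$. Apply Lemma~\ref{kodaira} to $A=\LL_\lambda-K_Y-D-\epsilon D'$. Only $\epsilon$ depends on the level.
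\end{proof}

\subsection{Proof of Proposition~\ref{control}}

Put $W=V\otimes\nabla_e$.

\emph{Step 1. High weight.} By Kempf vanishing, $\W\otimes\omega^m$ is the derived direct image from $Y$ of a bundle filtered by $\dim V$ line bundles $\LL_\lambda$. Their weights satisfy Lemma~\ref{vanish} if $e$ is large and $m\ge m_0(W)$. Then $\W\otimes\omega^m(-D)$ has no higher cohomology. Its $H^0$ is filtered by the $H^0(Y,\LL_\lambda(-D))=\mathcal S_\lambda/p$, so is controlled.

\emph{Step 2. All weights.} We follow \cite{Box,GK}. Let $Z\subseteq\mathcal Z$ be cut out successively by sections of powers of $\omega$ that are not zero divisors. By Step~1 and the resulting exact sequences, there is $m(Z)$ such that, for $m\ge m(Z)$, the sheaf $\W\otimes\omega^m(-D)|_Z$ has no higher cohomology and all its sections lift to $\A$.

Powers of the sections in (Z3) for the components of $Z$ glue on $Z_{\rm red}$, and a $p$-power of the result lifts to $Z$. Since $Z$ is Cohen--Macaulay, this gives a section of $\omega^b|_Z$ that is not a zero divisor, with $b$ as large as we wish. Let $Z'$ be its zero scheme. Given any $m$, take $m+b\ge m(Z)$ and use
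$$0\to\W\otimes\omega^m|_Z\to\W\otimes\omega^{m+b}|_Z\to\W\otimes\omega^{m+b}|_{Z'}\to0 .$$
Descending induction on the codimension shows that $H^i(\W\otimes\omega^m(-D)|_Z)$ is controlled for all $Z,i,m$.

The same applies to $W^\vee$, so Serre duality shows that $H^i(\W)$ is controlled. Hence so is the cohomology of $\W|_D$.

\emph{Step 3. The boundary.} Write $D=D_0\cup D_1$, where $D_0$ is the union of the components lying over zero-dimensional cusps and $D_1$ is the union of the others. Over such a cusp, $D_0$ is the free quotient by $\Gamma(n)\le G_g$ of a union $\widetilde D_0$ of complete toric varieties, on which $\W$ is constant with fibre $W$.

Each closed stratum of $\widetilde D_0$ has $R\Gamma(\OO)=\overline\F_p$. So the coherent cohomology of a union of closed strata is the cohomology of its poset of cones. For $\widetilde D_0$, this poset is homotopy equivalent to the positive cone, hence contractible. In the limit we get
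$$H^i(D_0,\W)=\Ind\,\mathbf H^i(W).$$
This identification commutes with pullback in the whole prime-to-$p$ tower. The tower is tamely ramified, so the complexes at finite level are the derived invariants of those at infinite level. The identification is therefore Hecke equivariant, as in the formalism of \cite[\S\S2--3]{NT}.

The poset for the preimage of $D_0\cap D_1$ maps equivariantly to the building: send a cone to the common radical of the forms in its boundary face. So the classes in $\Ind\,\mathbf H^i_!(W)$ vanish on $D_0\cap D_1$, and by Mayer--Vietoris they extend to $D$. They thus form a subquotient of a controlled family. \qed

\section{Galois representations}\label{S4}

In this section and the next, $r,\ell_i,N,p$ are as in Theorem~\ref{D}. Let $k$ be a finite field of characteristic $p$, large enough to contain all residual eigenvalues below. Let $\OO$ be its Witt ring, fix $a\ge1$, and put $\Lambda=\OO/p^a$. Frobenius elements are geometric, and $\Gal_v$ denotes a decomposition group in $\Gal_\Q$.

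\subsection{Local-global compatibility}

For $g=3,4$, the space of modular symbols
$$\Sigma_g=\mathrm{Hom}_{\GL_g(\Q)}\big(\St_g,C^\infty(\GL_g(\mathbb A_f),\Lambda)\big)$$
is an admissible representation of $\GL_g(\mathbb A_f)$ under right translation. Its invariants under a neat compact open subgroup are the $H_c^{g-1}$ of the corresponding locally symmetric space. Write $e=\varepsilon_4\varepsilon_3$, where
$$\varepsilon_3=e^1_{3,\ell_1}e^+_{3,\ell_2}e^+_{3,\ell_3},\qquad\varepsilon_4=e^0_{4,\ell_1}e^+_{4,\ell_4}.$$

Let $Q$ be a finite set of primes not dividing $Np$, and $TU$ the upper triangular Borel subgroup. Define $J_Q$ as follows: take the vectors of $\Sigma_g$ of level $N$ away from $Q$, apply $\varepsilon_g$, take $U(\Q_Q)$-coinvariants, and take invariants under $\prod_{q\in Q}T(1+q\Z_q)$. It is a finite module over the $\OO$-algebra $\T_Q$ generated by $T(\Q_Q)$ and the spherical Hecke operators outside $NpQ$. For $x\in\Q_q^\times$, let $t_{q,i}(x)$ be the diagonal matrix with $x$ in position $i$. Put
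$$P_v(X)=\sum_{i=0}^g(-1)^iv^{i(i-1)/2}T_{v,i}X^{g-i}.$$

Let $\tau_i$ generate a Sylow pro-$r$ subgroup of inertia at $\ell_i$. A finite $\Z_p[\Gal_p]$-module is \textbf{$h$-bounded} if it is a quotient of a lattice in a crystalline representation with Hodge--Tate weights in $[-h,h]$. This property is stable under sums, subquotients and unramified twists.

\begin{proposition}\label{galois}
Let $\m$ be a maximal ideal in the support of $J_\emptyset$.
\begin{enumerate}
\item There is a semisimple $\bar\rho\colon\Gal_\Q\to\GL_g(k)$, unramified outside $Np$, with Frobenius polynomials $P_v\bmod\m$. If $g=4$, then $\bar\rho(\tau_1)=1$. If $g=3$, then $\bar\rho(\tau_1)$ has exactly one eigenvalue different from $1$, $\bar\rho(\tau_2)\ne1$, and $\bar\rho$ is absolutely irreducible.
\item Let $g=3$ and fix $s$. There are $c,h$ with the following property. Let $Q$ consist of $s$ primes $q\equiv1\pmod p$ at which $\bar\rho(\Frob_q)$ has eigenvalues $\alpha_{q,i}$ such that the seven elements $1,\alpha_{q,i}^{\pm1}$ are distinct. Let $\m_Q$ be the maximal ideal of $\T_Q$ given by $\m$, $t_{q,i}(q)=\alpha_{q,i}$ and $t_{q,i}(\Z_q^\times)=1$. Then the image of $\T_Q$ in $\mathrm{End}(J_{Q,\m_Q})$ has an ideal $I\ni p$ with $I^c=0$, modulo which $\bar\rho$ lifts to a representation $\rho$ such that:
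\begin{itemize}
\item $\rho$ is unramified outside $NpQ$, with Frobenius polynomials $P_v$;
\item $\rho|_{\Gal_p}$ is $h$-bounded;
\item for $q\in Q$, $\rho|_{\Gal_q}=t_{q,1}\oplus t_{q,2}\oplus t_{q,3}$ via class field theory.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
We use two inputs. First, Scholze \cite[Theorem V.4.1]{Sch} attaches to the Hecke algebra of a cohomology group of $\GL_g$ with coefficients in $\Lambda$ a $g$-dimensional determinant with Frobenius polynomials $P_v$. It is defined modulo a nilpotent ideal whose exponent depends only on $g$.

Second, a cuspidal representation $\Pi$ of $\Sp_{2g}$ occurring in $\mathcal S_\lambda$ or its dual has a $(2g+1)$-dimensional Galois representation $R_\Pi$, crystalline at $p$ with weights $0,\pm(\lambda_i-i)$. If $v\ne p$ and $\sigma$ occurs in the normalized Siegel Jacquet module of $\Pi_v$, then the semisimple Weil parameter of $R_\Pi$ at $v$ is that of $\sigma\boxplus1\boxplus\sigma^\vee$. See \cite{Art}, \cite[\S V.1]{Sch}, \cite[Theorem 2.1.1]{BLGGT} and \cite[Proposition 4.1]{Moe}.

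Let $S$ be the set of primes other than $p$ dividing $NQ$. The operations defining $J_Q$ at the primes of $S$ form an exact functor $\mathcal J$. By Lemma~\ref{bdry} at $\ell_g$, we have $\mathcal J\mathbf H^i=\mathcal J\mathbf H^i_!$ and $J_Q=\mathcal J\mathbf H^{g-1}(\Lambda[\GL_g(\Z_p/N)])$.

Given a finite set $\Theta$ of weights, apply the Siegel Jacquet functor and then $\mathcal J$ to the $\mathcal S_\lambda$ with $\lambda\in\Theta$ and to their duals. The resulting modules are torsion free. Let $\mathfrak n_\Theta$ be the common kernel of the finitely many characters $x$ of $\widetilde\T[T(\Q_Q)]$ that occur in them. In characteristic zero cusp forms are semisimple, and the Borel Jacquet module of each $\Pi_q$ has dimension at most $2^gg!$. So the power $(2^gg!)^s$ of $\mathfrak n_\Theta$ kills these modules.

We claim that for each $V$ of finite length and each $i$, some $\mathfrak n_\Theta^c$ kills $\mathcal J\mathbf H^i(V)$, with $\Theta$ and $c$ independent of $Q$. For $V\otimes\nabla_e$ this follows from Proposition~\ref{control}, since a representation is a quotient of the Jacquet module of its induction. In general we may assume that $V$ is simple, hence algebraic. It embeds in $V\otimes\nabla_e$ for large even $e$, and induction on $i$, applied to the cokernel, proves the claim.

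Let $I$ be generated by $p$, $\mathfrak n_\Theta$ and Scholze's ideal, and let $A$ be the quotient of the localized Hecke algebra by $I$. The ring $B=\widetilde\T[T(\Q_Q)]/\mathfrak n_\Theta\subset\prod_x\overline\Z_p$ is finite over $\OO$ and maps to $A$. By Chebotarev, the characteristic polynomials of the family $(R_x)$ have coefficients in $B$, and
\begin{equation}\label{factor}
\text{they map to those of }\rho_0\oplus1\oplus\rho_0^\vee,
\end{equation}
where $\rho_0$ is a fixed Tate twist of Scholze's determinant.

(1) Take $Q=\emptyset$. If the level $\ell$ vectors of an irreducible representation of $\GL_g(\Q_\ell)$ contain a character of $\GL_g(\F_\ell)$, then its parameter is tame and a generator of tame inertia acts by the corresponding semisimple class \cite[Appendix]{SZ}. So, by \eqref{factor}, for each $\ell_i$ occurring in $\varepsilon_g$, the matrix $\bar\rho(\tau_i)$ has as many eigenvalues different from $1$ as one of the selected labels.

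A Frobenius element at $\ell_i$ conjugates $\tau_i^{\ell_i}$ to $\tau_i$. For $g=3$, it follows that $\bar\rho(\tau_3)$ has three distinct eigenvalues and that Frobenius permutes its eigenlines cyclically. Hence $\bar\rho$ is absolutely irreducible.

(2) By irreducibility the determinant comes from a representation $\rho$ \cite[Theorem 2.22]{Che}. The eigenvalues of $\tau_1$ show that $\bar\rho_0\not\cong\bar\rho_0^\vee$. So $\rho_0\oplus1\oplus\rho_0^\vee$ maps $A[\Gal_\Q]$ onto $M_3(A)\times A\times M_3(A)$. Taking traces in \eqref{factor}, we see that an element of $B[\Gal_\Q]$ killed by all the $R_x$ is killed by $\rho_0$. Thus $\rho_0$ is a finite module over the image of $B[\Gal_\Q]$ in $\prod\mathrm{End}(R_x)$. Under left multiplication this image is a lattice in a sum of copies of the $R_x$. This gives boundedness at $p$.

Since $q\equiv1\pmod p$ and the $\alpha_{q,i}$ are distinct, $\rho|_{\Gal_q}$ is a sum of three characters $\chi_i$. For every uniformizer $z$ of $\Q_q$, \eqref{factor} gives
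$$(X-1)\prod_{i,\pm}\big(X-\chi_i(z)^{\pm1}\big)=(X-1)\prod_{i,\pm}\big(X-t_{q,i}(z)^{\pm1}\big).$$
The seven roots are residually distinct, so $\chi_i=t_{q,i}$.
\end{proof}

\subsection{Bounded lifts}

Let $R$ be the universal lifting ring over $k$ of a representation $\Gal_p\to\GL_3(k)$. Let $R^h$ be its quotient classifying $h$-bounded lifts.

\begin{lemma}\label{EG}
For every $h$, $\dim R^h\le12$.
\end{lemma}

\begin{proof}
The Emerton--Gee stack $\mathcal X$ of rank $3$ for $\Q_p$ has $\dim\mathcal X_{\rm red}=3$, and $R$ is versal for its special fibre, with nine framing variables \cite[Theorem 1.2.1 and \S3.6]{EG}. So the quotient $R'$ of $R$ cut out by $\mathcal X_{\rm red}$ has dimension at most $12$. Points with values in $k'[[t]]$, for $k'/k$ finite, are dense in $\mathrm{Spec}\,R^h$. It is enough to show that each factors through $R'$.

Let $\mathbf D_n$ be the $(\varphi,\Gamma)$-module of such a point modulo $t^n$, a free module over $k'((T))[t]/t^n$. We show that $\varprojlim\mathbf D_n$ descends to $k'[[t]]((T))$. This gives a morphism from the reduced scheme $\mathrm{Spec}\,k'[[t]]$ to $\mathcal X$, as required.

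After a Tate twist, the image of a Wach module \cite{Ber} is an $\F_p[[T]]$-lattice $\mathfrak N\subset\mathbf D_n$ with
\begin{equation}\label{wach}
T^{2h(p-1)}\mathfrak N\subseteq\varphi^*\mathfrak N\subseteq\mathfrak N,\qquad(\gamma-1)\mathfrak N\subseteq T\mathfrak N\quad(\gamma\in\Z_p^\times).
\end{equation}
Such lattices are finite in number and closed under sums. The largest is stable under all automorphisms, hence under $k'[[t]]$. By finiteness we can choose $k'[[t]]$-stable solutions $\mathfrak N_n$ with surjective transition maps.

The kernels of $\mathfrak N_{n+1}\to\mathfrak N_n$, divided by $t^n$, are an increasing sequence of lattices in $\mathbf D_1$. They satisfy \eqref{wach} by the snake lemma, so they are constant for $n\ge n_0$. Then $t^{-n_0}\varprojlim_n\ker(\mathfrak N_n\to\mathfrak N_{n_0})$ is free of rank $3$ over $k'[[t,T]]$ and satisfies \eqref{wach}. Inverting $T$ gives the descent.
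\end{proof}

\section{Norms from Taylor--Wiles levels (Proof of Theorem~\ref{D})}\label{S5}

Adjoining the fourth basis vector defines $\St_3\to\St_4$. Together with restriction of functions, this gives a $\GL_3(\mathbb A_f)$-equivariant \textbf{period map} $\mathrm{per}\colon\Sigma_4\to\Sigma_3$.

The space $\Sigma_4(N)$ of vectors of level $N$ is $\mathrm{Hom}\big(H_0(G_4,\St_4\otimes\Z[\GL_4(\Z/N)]),\Lambda\big)$. The value of $\phi\in\Sigma_4(N)$ on $\ap\otimes e$ is $\mathrm{per}(e\phi)(\ap)(1)$. Since $a$ is arbitrary, it suffices to show that $\mathrm{per}$ kills $e\Sigma_4(N)$.

Suppose it does not. Take a submodule for the Hecke algebra of $\GL_4$, minimal among those not killed by $\mathrm{per}$. We obtain $\phi\in e\Sigma_4(N)$ and a maximal ideal $\m'$ in its support with
\begin{equation}\label{phi}
y:=\mathrm{per}(\phi)\ne0,\qquad\mathrm{per}(\m'\phi)=0.
\end{equation}
From now on $J_Q$ refers to $g=3$, so $y\in J_\emptyset$. Choose $\m$ with $y_\m\ne0$. Let $\bar\rho$ and $\bar\rho'$ be the representations of dimensions $3$ and $4$ attached to $\m$ and $\m'$.

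\subsection{Auxiliary primes}

Fix $n\ge a$ and let $\Gal'=\Gal_{\Q(\mu_{p^n})}$. Call $\sigma\in\Gal'$ \textbf{admissible} if the eigenvalues $\alpha_i$ of $\bar\rho(\sigma)$ make $1,\alpha_i^{\pm1}$ distinct, and none of them is an eigenvalue of $\bar\rho'(\sigma)$.

Let $\g$ be the adjoint module $\mathfrak{gl}_3(k)$ if $p$ is odd and $\mathfrak{sl}_3(k)$ if $p=2$. Let $\mathbf V\subseteq H^1(\Gal_\Q,\g(1))$ consist of the classes unramified outside $Np\infty$, and let $s=\max(1,\dim\mathbf V)$.

\begin{lemma}\label{TW}
We have $H^0(\Gal_\Q,\g(1))=0$. There is a set $Q$ of $s$ primes with admissible Frobenius, and for each $q\in Q$ an eigenprojector $\pi_q$ of $\bar\rho(\Frob_q)$, such that the forms $c\mapsto\tr(\pi_qc(\Frob_q))$ have trivial common kernel on $\mathbf V$.
\end{lemma}

\begin{proof}
\emph{Step 1. The image.} Let $\mathcal N\le\Gal'\cap\ker\bar\rho'$ be the normal closure of $\tau_1$ in $\Gal_\Q$. The conjugates of $\bar\rho(\tau_1)$ have the form $1+(\xi-1)\pi$, where $\pi$ is a projector of rank one and $\xi$ has order at least $r$. The corresponding groups $\{1+(x-1)\pi:x\ne0\}$ generate a connected algebraic group $\mathbf G$, normalized by the irreducible image of $\bar\rho$.

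By Clifford theory, $\mathbf G$ is irreducible or diagonalizable. In the first case it is $\GL_3$, because it does not lie in an orthogonal similitude group and has nontrivial determinant. In the second case it is the full diagonal torus, and $\bar\rho$ is monomial.

In the monomial case, $\bar\rho(\tau_2)$ is diagonal with distinct eigenvalues $\xi',\xi'^{\ell_2},1$. So Frobenius at $\ell_2$ induces a transposition, and $\Gal_\Q$ maps onto $S_3$. The image of $\Gal'$ contains $A_3$. If $p=3$ it is all of $S_3$, because $\ell_2\equiv1\pmod3$.

Call $\sigma\in\Gal'$ \emph{regular} if $\mathbf G=\GL_3$, or if its image in $S_3$ has order prime to $p$. For regular $\sigma$, the coset $\bar\rho(\sigma)\mathbf G$ contains a matrix with distinct eigenvalues. The matrices $\bar\rho(\sigma)$ with $\sigma$ regular span $M_3(k)$. In particular $\bar\rho|_{\Gal'}$ is absolutely irreducible. So $\g(1)^{\Gal'}$ is $k(1)$ for odd $p$ and $0$ for $p=2$. This gives the vanishing of $H^0$, and shows that restriction to $\Gal'$ is injective on $\mathbf V$.

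\emph{Step 2. Interpolation.} Let $c\in\mathbf V$ satisfy $\tr(\pi c(\sigma))=0$ for all admissible $\sigma$ and all eigenprojectors $\pi$ of $\bar\rho(\sigma)$. By Chebotarev, it suffices to show that $c=0$ and that admissible elements exist.

Consider the deformation $(1+\epsilon c)\bar\rho$ of $\bar\rho|_{\Gal'}$ over the dual numbers. The variation of its trace, $\delta(\sigma)=\tr(c(\sigma)\bar\rho(\sigma))$, vanishes on admissible elements. As $r\ne p$, the deformation still maps each conjugate of $\tau_1$ to a matrix $1+(\xi-1)\tilde\pi$ with $\tilde\pi$ a projector.

Let $\sigma$ be regular. Choose conjugates $h_1,\dots,h_t$ of $\tau_1$ whose one-parameter groups have dense product in $\mathbf G$. On the elements $\sigma h_1^{i_1}\cdots h_t^{i_t}$, both $\bar\rho$ and $\delta$ are polynomials of degree at most one in each $x_j=\xi^{i_j}$. Such an element is admissible when
$$\Phi(X)=\mathrm{disc}(X)\,\det(X\otimes X-1)\,\det(X\otimes1-1\otimes\bar\rho'(\sigma))$$
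is nonzero at its image $X$. The polynomial $\Phi$ has degree $36$. It is not identically zero on $\bar\rho(\sigma)\mathbf G$, since $\mathbf G$ contains the scalars. As $r>37$, admissible elements exist. Moreover $\delta\Phi$ vanishes on $\langle\xi\rangle^t$, hence identically. Therefore $\delta(\sigma)=0$.

\emph{Step 3. Conclusion.} If $\mathbf G=\GL_3$, then $\delta=0$ on $\Gal'$. Deformations of an absolutely irreducible representation are determined by their traces, so $c=0$.

In the monomial case, let $u\in\Gal'\cap\ker\bar\rho$. Then $\tr(c(u)\bar\rho(\sigma))=\delta(u\sigma)-\delta(\sigma)=0$ for all regular $\sigma$, so $c(u)=0$. Thus $c|_{\Gal'}$ comes from $H^1(\bar\rho(\Gal'),\g)$. The diagonal subgroup has order prime to $p$, so this group is $H^1(W',\mathfrak t)$, where $W'\le S_3$ and $\mathfrak t$ is the diagonal part of $\g$. It vanishes because $\mathfrak t$ is free over a Sylow $p$-subgroup of $S_3$.
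\end{proof}

Fix such a $Q$, and number the eigenvalues so that $\pi_q$ corresponds to $\alpha_{q,1}$. Put $\Delta_q=\Z_q^\times/(\Z_q^\times)^{p^n}$ and $\Delta=\prod_q\Delta_q\cong(\Z/p^n)^s$. The first coordinate defines a map $T(\Z_Q)\to\Delta$. Let $Y_Q\subseteq J_{Q,\m_Q}$ be the submodule fixed by its kernel, and let $\mathrm N_\Delta=\sum_{\delta\in\Delta}\delta$.

\begin{lemma}\label{iwahori}
The module $Y_Q^\Delta$ embeds in $J_\emptyset$, and the image of $y$ in $J_{Q,\m_Q}$ is nonzero.
\end{lemma}

\begin{proof}
The $T(\Z_q)$-invariants of the Jacquet module are the Iwahori invariants. Since $q=1$ in $\Lambda$, the Iwahori Hecke algebra is $\Lambda[\Z^3\rtimes S_3]$. Here $\Z^3$ acts by the $t_{q,i}(q)$, whose elementary symmetric functions act on spherical vectors as the $T_{q,i}$; compare \cite[\S5]{KT}. The group $S_3^Q$ permutes the generalized eigenspaces for the orderings of the $\alpha_{q,i}$ simply transitively. It fixes $y_\m$, so every component of $y_\m$ is nonzero. The sum over $S_3^Q$ is injective on each of these eigenspaces, and it is the trace to level $N$.
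\end{proof}

\subsection{Periods are norms}

\begin{proposition}\label{norm}
For every $n\ge a$, $\mathrm N_\Delta Y_Q\ne0$.
\end{proposition}

\begin{proof}
Let $\overline{\rm per}$ be the period map followed by the projection to $U(\Q_Q)$-coinvariants. Fix $q\in Q$, let $t_q=\mathrm{diag}(q,1,1,1)$, and let $\psi\in\Sigma_4$ be fixed by $\GL_4(\Z_q)$. Let $\mathcal U^j\psi=\sum_u ut_q^j\psi$, where $u$ runs over the unipotent matrices with off-diagonal entries in the first row, taken modulo $q^j$. The classical Hecke relation is
$$\sum_{i=0}^4(-1)^iq^{i(i-1)/2}\,\mathcal U^{4-i}T_{q,i}\psi=0.$$
(It is an identity between integral combinations of cosets, and can be checked on unramified principal series.)

The entries $(1,2)$ and $(1,3)$ of $u$ lie in $U\subset\GL_3$, and $q=1$ in $\Lambda$. Hence
$$\overline{\rm per}(\mathcal U^j\psi)=\overline{\rm per}(t_q^j\psi)+\sum_{0\ne b\in\Z/q^j}\overline{\rm per}\big(u_{14}(b)t_q^j\psi\big).$$
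A matrix $\mathrm{diag}(x_1,x_2,x_3)\in T(\Z_q)$ sends the term of index $b$ to that of index $x_1b$. So the last sum is $\mathrm N_{\Delta_q}$ applied to the subsum over $b\in q^{\mathbb N}(\Z_q^\times)^{p^n}$, and this subsum is fixed by the kernel of $T(\Z_q)\to\Delta_q$.

Thus $\overline{\rm per}\big(\sum_i(-1)^it_q^{4-i}T_{q,i}\psi\big)=\mathrm N_{\Delta_q}\overline{\rm per}(\Xi_q\psi)$, for a fixed combination $\Xi_q$ of elements of $\GL_4(\Q_q)$. Apply this at all $q\in Q$ to $\phi$, and use \eqref{phi}. After localizing at $\m_Q$ we find
$$\prod_{q\in Q}\det\big(t_{q,1}(q)-\bar\rho'(\Frob_q)\big)\cdot y\in\mathrm N_\Delta Y_Q.$$
By admissibility the factors act invertibly, and $y$ has nonzero image by Lemma~\ref{iwahori}.
\end{proof}

\subsection{Norms vanish}

The next proposition contradicts Proposition~\ref{norm}, and so completes the proof of Theorem~\ref{D}.

\begin{proposition}
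For all large $n$, $\mathrm N_\Delta Y_Q=0$.
\end{proposition}

\begin{proof}
All constants below are independent of $n$ and $Q$. Let $\T$ be the image of $\T_Q$ in $\mathrm{End}(Y_Q)$. Take $I$ and $\rho$ from Proposition~\ref{galois}, and put $A=\T/I$.

\emph{Step 1. The dimension count.} We show that
\begin{equation}\label{hilbert}
\dim_kA/\m_A^i\le Ci^{s-1}\qquad(i\ge1).
\end{equation}
Let $u$ be the number of places dividing $Np\infty$. Suppose first that $p$ is odd. Let $R_Q$ be the $k$-algebra classifying deformations of $\bar\rho$ that are unramified outside $NpQ$, are $h$-bounded at $p$, and have second and third characters unramified at each $q\in Q$. It surjects onto $A$.

Framing at the $u$ places gives $R_Q[[z_1,\dots,z_{9u-1}]]$. This is an algebra over the completed tensor product $R^{\rm loc}$ of the local lifting rings. At a finite place $v\ne p$ the local ring has dimension $9$ \cite[Theorem 2.5]{Sho}. At $p$ it has dimension at most $12$, by Lemma~\ref{EG}. At $\infty$ it has dimension at most $4$, the dimension of the variety of involutions in $\GL_3$. So $\dim R^{\rm loc}\le9u-2$.

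At $q\in Q$, the tangent space of the local condition has dimension $h^0(\Gal_q,\g)+1$. Its annihilator consists of the unramified classes with $\tr(\pi_qc(\Frob_q))=0$. Thus the dual Selmer group vanishes, by Lemma~\ref{TW}. The Greenberg--Wiles formula then shows that the framed ring is generated over $R^{\rm loc}$ by $s$ elements, as in \cite[\S3.2]{Kis}. It is therefore a quotient of a fixed ring of dimension at most $(s-1)+(9u-1)$. Comparing Hilbert functions gives \eqref{hilbert}.

Now let $p=2$. We fix the determinant by twisting $\rho$ by $(\det\rho/\det\bar\rho)^{-1/3}$. The action of the centre shows that $\det\rho$ is a Dirichlet character modulo $2N\prod q$. So on inertia at $2$ the twist is by a fixed positive power of $\det\rho$, and the twisted representation is $h'$-bounded for a fixed $h'$. At $q$ we now require the ratio of the last two characters to be unramified.

Fixing the determinant lowers each of the $u-1$ dimension bounds at finite places by one, since the local conditions are stable under unramified twists. The Greenberg--Wiles formula for $\mathfrak{sl}_3$ gives $s+u-1$ generators. So the total is unchanged. The image of the deformation ring in $A$ contains $\Delta$, and $A$ is generated as a module over this image by the values of $\det\rho$ on $(\Z/2N)^\times$. This gives \eqref{hilbert} again.

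\emph{Step 2. A partial norm lies in $I$.} Let $\delta_q$ generate $\Delta_q$, and let $\mathfrak a_i\subset\T$ be the ideal generated by the $\delta_q^{p^i}-1$. By Lemma~\ref{iwahori}, the Pontryagin dual of $Y_Q$ has bounded length modulo $\mathfrak a_0$. By Cayley--Hamilton, a bounded power of each element of the maximal ideal of $\T$ lies in $\mathfrak a_0$. The embedding dimension of $A$ is bounded, so $\m_A^{c_1}\subseteq\mathfrak a_0A$ for a constant $c_1$. Hence $\m_A^{c_1sp^i}\subseteq\mathfrak a_iA$, and \eqref{hilbert} gives
$$\dim_kA/\mathfrak a_iA\le C'p^{i(s-1)}.$$
Fix $i$ with $C'<p^i$, and let $n\ge i$. Then $k[\Delta/\Delta^{p^i}]\to A/\mathfrak a_iA$ is not injective, so it kills the socle. With the notation
$$\nu_b=\prod_{q\in Q}\ \sum_{x=0}^{p^i-1}\delta_q^{p^bx},$$
this says that $\nu_0\in\mathfrak a_i+I$.

\emph{Step 3. The full norm.} Fix $b_0$ with $p^{b_0}\ge c$. Raising to the power $p^b$ gives $\nu_b\in\mathfrak a_{b+i}+p\T$ for all $b\ge b_0$. So the norm from the $\Delta^{p^{b+i}}$-invariants of $Y_Q$ to its $\Delta^{p^b}$-invariants is multiplication by an element of $p\T$. If $n\ge b_0+ai$, then $\mathrm N_\Delta$ factors through $a$ successive norms of this kind. It vanishes because $p^aY_Q=0$.
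\end{proof}

\section{Growth of Betti numbers (Proof of Theorem~\ref{C})}\label{S6}

\begin{lemma}\label{complex}
Let $f(d)\ge2$, and let $F_\bullet\to\St_d$ be a resolution as in (S1). There is a complex of $G_d$-modules $P_\bullet\to\St_d$, and a chain map $F_{<f(d)}\to P_\bullet$ over the identity of $\St_d$, such that each $P_i$ is a finite sum of modules $\Ind_H^{G_d}\bigotimes_b\St(V_b)$. Here $\Q^d=\bigoplus V_b$, the group $H$ is the stabilizer of this ordered decomposition, at least two of the $V_b$ have dimension at least $4$, and $\sum f(\dim V_b)\ge f(d)$.
\end{lemma}

\begin{proof}
Consider the subcomplex of the building spanned by the subspaces whose dimension is at most $5f(d)-5$ and is congruent to $0$ or $4$ modulo $5$. There are $2f(d)-2\ge f(d)$ such dimensions, so this subcomplex is $(f(d)-2)$-connected \cite{Bjo}. Tensor its augmented chain complex with $\St_d$. By (S3), the terms are sums of induced modules of the stated form. The chain map exists by exactness, and it lands in a subcomplex with finitely many summands.

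The first and last $V_b$ have dimension at least $4$. Finally, $f(x'-x)=f(x')-f(x)$ whenever $x\le x'$ are congruent to $0$ or $4$ modulo $5$. The inequality follows by telescoping, since $d\ge5f(d)-1$ and $f$ is nondecreasing.
\end{proof}

\begin{proposition}\label{betti}
For each $d$ there are $m,C$ and $\theta<1$ with the following property. Let $K$ be a field and $M$ a squarefree integer. Let $W$ be a finite-dimensional $KG_d$-module on which a principal congruence subgroup of level $N'$ prime to $M$ acts trivially. Put $L=K[\GL_d(\Z/M)]\otimes W$. Then
$$\dim H_i(G_d,\St_d\otimes L)\le C\theta^{w_m(M)}\dim L\qquad(i<f(d)).$$
\end{proposition}

\begin{proof}
There is nothing to prove for $d\le3$. Let $d\ge4$ and $i=0$. The $G_d$-module $W$ is a summand of a $\GL_d(\Z/N')$-module. So, by (S2) and Corollary~\ref{pairs}, the homology is a quotient of $(1-E)L$. This settles $d\le8$.

For $d\ge9$ we use induction. By Lemma~\ref{complex}, the hyperhomology of $P_\bullet\otimes L$ surjects onto $H_i(G_d,\St_d\otimes L)$. So it suffices to bound $H_i(H,\bigotimes\St(V_b)\otimes L)$ for $i<f(d)$ and finitely many decompositions.

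Put $d_b=\dim V_b$. Then $H$ is a congruence subgroup of $\prod G_{d_b}$ of bounded level. We may move the primes dividing this level from $M$ to $N'$. By Shapiro's lemma, we are left with the homology of $\prod G_{d_b}$ with coefficients in
$$\bigotimes_b\big(\St_{d_b}\otimes K[\GL_{d_b}(\Z/M)]\big)\otimes W',$$
where $W'$ has level prime to $M$ and the finite-dimensional factors have total dimension $O(\dim L)$.

Take homology one factor at a time. Each step preserves the form of the coefficients for the remaining factors, and multiplies the dimension by $O(1)$. In total degree $i<f(d)\le\sum f(d_b)$, some factor is taken in a degree below $f(d_b)$. By induction that step gains a factor $O(\theta^{w_m(M)})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $L=K[\GL_d(\Z/N)]$, and let $M$ be the product of the primes dividing $N$ exactly once. Then $H_j(G_d,L)$ is a sum of $\dim L/[G_d:\Gamma(N)]$ copies of $H_j(\Gamma(N),K)$. Split $L$ by the idempotent $E'$ of a good pair. The part $(1-E')L$ contributes $O(\theta^{w_m(N)}\dim L)$. The part $E'L$ contributes a summand of $H_{j-d+1}(G_d,\St_d\otimes L)$, which Proposition~\ref{betti} bounds.
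\end{proof}

\section{Bounding torsion (Proof of Theorems~\ref{A} and~\ref{B})}\label{S7}

Let $N$ run through a rich sequence. Put $L=\Z[\GL_d(\Z/N)]$, with its standard Euclidean metric, and let $n$ be its rank.

If $A$ is a self-adjoint endomorphism of a Euclidean lattice $L'$, and $\det'A$ is the product of its nonzero eigenvalues, then the action on $L'/\ker A$ shows that
\begin{equation}\label{det}
[L':\ker A\oplus AL']=|{\det}'A|\le\max(1,\|A\|)^{\operatorname{rank}L'}.
\end{equation}
This index bounds the torsion of $L'/AL'$. Taking $A=\partial\partial^*$ gives a form of Gabber's inequality (compare \cite{ABFG}): for every lattice $L'$ on which $G_d$ acts by isometries,
\begin{equation}\label{gabber}
\log|H_j(G_d,L')_\tors|=O(\operatorname{rank}L').
\end{equation}

\begin{proposition}\label{sttors}
For $i<f(d)$, $\log|H_i(G_d,\St_d\otimes L)_\tors|=o(n)$.
\end{proposition}

\subsection{Degree zero}

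By (S1) and (S2), $H_0=L/\mathcal R$, where $\mathcal R$ is spanned by vectors of bounded length. Let $b_1,\dots,b_t$ generate the annihilator of $\ap\in\St_3$ in $\Z G_3$, and put $A=\sum b_i^*b_i$. Then $AL\subseteq\mathcal R$. The kernel of $A$ has the same rank as $H_0(G_3,\St_3\otimes L)$, which is $o(n)$ by (S1) and (S4).

Fix $\eta>0$. By richness, Corollary~\ref{pairs} provides idempotents of mass at least $1-\eta$, with $M$ bounded along the sequence. For either pair, put $\bar L=(1-E)L$. At the good primes, $H_0$ agrees with $\bar L/(1-E)\mathcal R$. Since $A$ commutes with $E$, this is a quotient $B/R$ of $B=\bar L/A\bar L$.

Let $L_0=L\cap\ker A\cap\ker E$. By \eqref{det}, and because $E$ has bounded denominators, $L_0$ embeds in $B$ with index at most $e^{O(\eta n)+o(n)}$. Identify $B\otimes\mathbb R$ with $L_0\otimes\mathbb R$ by orthogonal projection. Then $R$ contains a free subgroup of finite index spanned by $o(n)$ vectors of bounded length, so of covolume at most $e^{o(n)}$. Every sublattice of $L_0\subseteq\Z^n$ has covolume at least $1$. Comparing covolumes in the saturation of $R$ gives
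$$|(B/R)_\tors|\le[B:L_0]\,e^{o(n)}\le e^{O(\eta n)+o(n)}.$$
Multiply the bounds for the two pairs and let $\eta\to0$. This proves Proposition~\ref{sttors} for $i=0$.

\subsection{Higher degrees}

Small torsion is not preserved by extensions of complexes, so we use a stronger property. Consider sequences of complexes of based free abelian groups, with ranks $O(n)$ and boundary maps of norm $O(1)$ in each degree. We call $n$ the \emph{size}.

Such a sequence is \textbf{small in degree $j$} if, for all $R,\eta>0$, there is $R'$ such that eventually the following holds: the $j$-cycles of norm at most $R\sqrt n$ fall into at most $e^{\eta n}$ classes, and two cycles in one class differ by the boundary of a chain of norm at most $R'\sqrt n$.

This property is invariant under homotopy equivalences of bounded norm. It also passes from a based subcomplex and its quotient to the whole complex. Indeed, first sort the cycles by their images in the quotient. Within a class, differences from a fixed cycle are, up to boundaries of chains of norm $O(\sqrt n)$, cycles of norm $O(\sqrt n)$ in the subcomplex. Sort these in turn.

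\begin{lemma}\label{tensor}
Let $C^1,\dots,C^t$ be such sequences, of sizes $n_b$. Suppose that $H_x(C^b)$ is generated by $o(n_b)$ elements for $x<f_b$. Suppose also that at least two of the $C^b$ have rational Betti numbers $o(n_b)$ in all degrees. Then $C=\bigotimes C^b$, of size $n=\prod n_b$, is small in degrees $j<\sum f_b$.
\end{lemma}

\begin{proof}
Let $\Lambda_x$ be the lattice of integral harmonic $x$-chains. Its dual $\Lambda_x^*$ is the harmonic projection of the integral chains. Consider the three quantities
$$\log|H_x{}_{,\tors}|,\qquad\log[\Lambda_x^*:\Lambda_x],\qquad\sum_{0<\mu<1}\log(1/\mu),$$
where $\mu$ runs over the eigenvalues of the Laplacian in degree $x$. By \eqref{det}, each is $O(n_b)$ for $C^b$. We improve each bound for $C$.

(a) \emph{We have $\log|H_j(C)_\tors|=o(n)$.} Use Smith normal form to split $C^b$, up to contractible summands, into pieces $\Z$ and $\Z\xrightarrow{m}\Z$ with $m>1$. A product of pieces contributing to $H_j$ has a factor whose homology lies in a degree below $f_b$. There are $o(n_b)$ such pieces. If another factor is torsion, bound the torsion of the product by a fixed power of its $m$; these products contribute $o(n)$ in total. Otherwise all the other factors are free, and one of them has only $o(n_{b'})$ choices. These products also contribute $o(n)$.

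(b) \emph{For all $x$, the rank of $\Lambda_x$ and $\log[\Lambda_x^*:\Lambda_x]$ are $o(n)$.} The harmonic lattice of $C$ is the tensor product of those of the factors. Its log discriminant is a sum of terms, each equal to $O(n_b)$ times a product of Betti numbers of the other factors.

(c) \emph{We have $\sum_{0<\mu<\epsilon}\log(1/\mu)\le O(n/\log(1/\epsilon))+o(n)$.} Write $\mu=\sum\mu_b$ and choose $b$ with $\mu_b>0$. Summing $\log(1/\mu_b)$ gives $O(n_b)$. Another factor $b'$ has small Betti numbers, and therefore at most $o(n_{b'})+O(n_{b'}/\log(1/\epsilon))$ eigenvalues below $\epsilon$.

Now we count. A subspace of dimension $o(n)$ contains $e^{o(n)}$ integer points of norm $O(\sqrt n)$, as one sees by projecting it injectively to $o(n)$ coordinates. With (a) and (b), this shows that the $j$-cycles of norm at most $R\sqrt n$ lie in $e^{o(n)}$ homology classes. With (b) and a volume count, it also shows that the torus $(\Lambda_{j+1}\otimes\mathbb R)/\Lambda_{j+1}$ is covered by $e^{o(n)}$ balls of radius $\sqrt n$.

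In each homology class fix one of these cycles $z_0$, and write the others as $z_0+\partial v$ with $v$ integral. The coexact part of $v$ lies in an ellipsoid with semiaxes $2R\sqrt{n/\mu}$. This is covered by $\prod_{0<\mu<\epsilon}3\sqrt{\epsilon/\mu}$ balls of radius $4R\sqrt{n/\epsilon}$. Sort the cycles by the balls containing the coexact and harmonic parts of $v$. By (c), for small $\epsilon$ there are at most $e^{\eta n}$ classes.

Within a class, $v-v'$ has norm $O_{R,\epsilon}(\sqrt n)$ after we subtract an element of $\Lambda_{j+1}$ and an integral boundary. For the latter, round a real primitive of the exact part.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sttors} for $f(d)\ge2$]
Take a summand $\Ind_H^{G_d}\bigotimes\St(V_b)$ from Lemma~\ref{complex}. Let $c$ be the index of $\bigoplus(V_b\cap\Z^d)$ in $\Z^d$, and let $H_N$ be the product of the principal congruence subgroups of level $cN$ of the factors. It is normal in $H\cap\Gamma(N)$, of bounded index.

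The sequence $cN$ is rich. So Proposition~\ref{betti}, which is uniform in the field, and (S4) give the hypotheses of Lemma~\ref{tensor}. Hence the complex computing $H_*(H_N,\bigotimes\St(V_b))$ is small in degrees below $f(d)$. The same holds for any sum of copies of it, by adding a tensor factor concentrated in degree $0$.

The bar resolution of $(H\cap\Gamma(N))/H_N$ and stability under extensions give smallness for the complex computing $H_*(H,\bigotimes\St(V_b)\otimes L)$. Taking extensions again gives it for $\widetilde P\otimes_{G_d}L$, where $\widetilde P$ is a free resolution of $P_\bullet$ of finite type.

There are chain maps $F_{<f(d)}\to\widetilde P\to F$ whose composite is homotopic to the inclusion. Every torsion class of $F\otimes_{G_d}L$ has a representative of norm $O(\sqrt n)$, namely the boundary of a rational chain with coefficients in $[0,1)$. In degrees below $f(d)$, the images of these representatives in $\widetilde P\otimes_{G_d}L$ lie in $e^{o(n)}$ homology classes. So there are $e^{o(n)}$ torsion classes.
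\end{proof}

\subsection{End of the proof}

Let $j\le d-2+f(d)$, and take the two pairs of Corollary~\ref{pairs} with mass at least $1-\eta$. At the primes good for a pair, $H_j(G_d,L)$ is the direct sum of $H_j(G_d,(1-E')L)$ and a summand of $H_{j-d+1}(G_d,\St_d\otimes L)$. By \eqref{gabber} and Proposition~\ref{sttors},
$$\log|H_j(G_d,L)_\tors|\le O(\eta n)+o(n).$$
Since $H_j(G_d,L)$ is a sum of $n/[G_d:\Gamma(N)]$ copies of $H_j(\Gamma(N),\Z)$, letting $\eta\to0$ proves Theorem~\ref{A} along rich sequences in the lower range.

For $j\ge\binom d2-f(d)$ use the same splitting. By (S1) and universal coefficients, $H_{j-d+1}(\Gamma(N),\St_d)$ has the same torsion as $H_{j'}(\Gamma(N),\Z)$, where $j'=\binom d2+d-2-j$ lies in the lower range.

It remains to treat density. The reciprocals of the primes in an invertible residue class have divergent sum. So, for each $m$ and $w$, the density of $\{N:w_m(N,y)<w\}$ tends to $0$ as $y\to\infty$. Given a set of positive upper density, choose numbers $y(m,w)$ for which these densities have sum less than that upper density. Then infinitely many elements of the set avoid any finite number of these exceptional sets, so the set contains a rich sequence.

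Consequently, for each $\epsilon>0$, the levels at which the ratio in Theorem~\ref{A} exceeds $\epsilon$ have density zero. A diagonal argument gives a set of density one along which the ratio tends to zero in all the degrees concerned. This proves Theorem~\ref{A}, and Theorem~\ref{B} is the case $d=4$. \qed

\begin{thebibliography}{BLGGT}
\bibitem[ABFG]{ABFG} M. Ab\'ert, N. Bergeron, M. Fr\k{a}czyk, D. Gaboriau, \emph{On homology torsion growth}, arXiv:2106.13051.
\bibitem[AGN]{AGN} M. Ab\'ert, T. Gelander, N. Nikolov, \emph{Rank, combinatorial cost, and homology torsion growth in higher rank lattices}, Duke Math. J. 166 (2017).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem[ACC+]{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
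\bibitem[And]{And} F. Andreatta, \emph{On two mod $p$ period maps: Ekedahl--Oort and fine Deligne--Lusztig stratifications}, arXiv:2103.12361.
\bibitem[Art]{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS, 2013.
\bibitem[AR]{AR} A. Ash, L. Rudolph, \emph{The modular symbol and continued fractions in higher dimensions}, Invent. Math. 55 (1979).
\bibitem[AGI+]{AGI} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[Ber]{Ber} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).
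\bibitem[Bj\"o]{Bjo} A. Bj\"orner, \emph{Some combinatorial and algebraic properties of Coxeter complexes and Tits buildings}, Adv. Math. 52 (1984).
\bibitem[BS]{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\bibitem[Box]{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, arXiv:1507.05922.
\bibitem[BM]{BM} M. Brou\'e, J. Michel, \emph{Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini}, J. Reine Angew. Math. 395 (1989).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[Che]{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[EvdG]{EvdG} T. Ekedahl, G. van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, Progr. Math. 269 (2009).
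\bibitem[EG]{EG} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215 (2023).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fuj]{Fuj} T. Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[GK]{GK} W. Goldring, J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[Har]{Har} N. Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).
\bibitem[KT]{KT} C. Khare, J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
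\bibitem[Kis]{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem[L\"uc]{Luc} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[MT]{MT} B. Mazur, J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem[M\oe]{Moe} C. M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands}, J. Lie Theory 19 (2009).
\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
\bibitem[Ree]{Ree} M. Reeder, \emph{The Steinberg module and the cohomology of arithmetic groups}, J. Algebra 141 (1991).
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015); arXiv:1306.2070.
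\bibitem[Sho]{Sho} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018).
\bibitem[SZ]{SZ} A. Silberger, E.-W. Zink, \emph{Explicit Shintani base change and the Macdonald correspondence for characters of $\GL_n(k)$}, J. Algebra 319 (2008).
\bibitem[Slu]{Slu} R. Slutsky, \emph{Sparse random covers and growth of torsion in first homology}, arXiv:2608.05037.
\bibitem[Ven]{Ven} A. Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi 7 (2019).
\end{thebibliography}

\end{document}
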